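\documentclass[twoside]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\db}{\bar{\partial}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Zero varieties in lineally convex domains of arbitrary type]
{Zero varieties of the Nevanlinna class in lineally convex domains of arbitrary type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Blaschke condition is known to characterize the zero divisors of the
Nevanlinna class in smooth lineally convex domains of finite type. We prove
that it does so in every bounded lineally convex domain of $\C^n$ with
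$\mathcal C^{1,\gamma}$ boundary, with no assumption on the type. The
condition remains sufficient when the boundary is only $\mathcal C^1$, and in
every bounded convex domain. The same results hold for the
Nevanlinna--Djrbachian classes.

The nonisotropic estimate of positive currents used in the finite type case is
false in this generality. We replace it by the construction of a
plurisubharmonic majorant of the potential, which also serves as the weight in
an $L^2$ estimate for the $\db$-equation.
\end{abstract}

\keywords{lineally convex, infinite type, $\db$-equation, Nevanlinna class}
\subjclass[2020]{32A60, 32A35, 32F17, 32W05}

\maketitle

\section{Introduction}

Charpentier, Dupain and Mounkaila proved in \cite{CDM14} that, in a smooth
bounded lineally convex domain of finite type, the divisors of the functions of
the Nevanlinna class are exactly those which satisfy the Blaschke condition.
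The weighted version of this theorem is in \cite{CD18}. The purpose of this
paper is to remove the finite type hypothesis from both results, together with
most of the smoothness.

Let $\Omega$ be a bounded domain in $\C^n$, $n\ge2$, and let $\delta$ be the
distance to $\partial\Omega$. If $\Omega$ has a $\mathcal C^1$ defining function
$r$, the Nevanlinna class $\mathcal N_0(\Omega)$ consists of the holomorphic
functions $f$ for which $\int_{\{r=-t\}}\log^+|f|\,d\sigma$ stays bounded as
$t\to0^+$, $\sigma$ being surface measure. For $s>0$, the Nevanlinna--Djrbachian
class $\mathcal N_s(\Omega)$ is defined by
$\int_\Omega\delta^{s-1}\log^+|f|<\infty$. If $X$ is a divisor and $\sigma_X$ is
its area measure, counted with multiplicities, we consider the condition
\begin{equation}\label{eq:B}
\int_\Omega\delta^{1+s}\,d\sigma_X<\infty .
\end{equation}
For $s=0$ this is the Blaschke condition.

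\begin{thm}\label{thm:main}
Let $\Omega$ be a bounded lineally convex domain in $\C^n$ with
$\mathcal C^{1,\gamma}$ boundary, $\gamma>0$, and let $s\ge0$. A divisor $X$ in
$\Omega$ is the zero divisor of a function of $\mathcal N_s(\Omega)$ if and only
if it satisfies \eqref{eq:B}.
\end{thm}

The boundary may be flat to any order, and it may contain analytic discs or
Levi-flat open sets. To our knowledge the theorem is new even for smooth convex
domains in $\C^2$. There, points of infinite type had been allowed only under
restrictions on their flatness (\cite{AC02,KR16}, see Section~\ref{sec:dbar}).

The sufficiency of \eqref{eq:B} holds for more domains, and with a stronger
conclusion. Fix any aperture $\alpha\ge2$ and, for $\xi\in\partial\Omega$, put
\[
\varphi^*(\xi)=\sup\{|\varphi(z)|:\ z\in\Omega,\ |z-\xi|<\alpha\delta(z)\}.
\]

\begin{thm}\label{thm:suff}
Let $\Omega$ be a bounded domain in $\C^n$ which is either convex, or lineally
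convex with $\mathcal C^1$ boundary. Every divisor satisfying \eqref{eq:B} is
the zero divisor of a holomorphic function $f$ such that
\[
\int_{\partial\Omega}(\log^+|f|)^*\,d\sigma<\infty\quad\text{if }s=0,
\qquad
\int_\Omega\delta^{s-1}\log^+|f|<\infty\quad\text{if }s>0 .
\]
\end{thm}

The proof goes as follows. Suppose that $X$ has a defining function $f$ such
that $|\log|f||$ is dominated, in the mean, by a suitable function $H$. In
Section~\ref{sec:dbar} we solve a $\db$-equation with the weight
$\delta^{1+s}/H$. This gives a new defining function whose logarithm has a
controlled radial derivative. In Section~\ref{sec:maj} we show that the new
function has a majorant $H'$ with $\|H'\|\le C(1+\|H\|)^{1/2}$, for a norm which
controls boundary integrals. The infimum of the norms of all majorants is
therefore bounded. The two theorems are deduced in Section~\ref{sec:zeros}.

\section{Solutions of the $\db$-equation for the radial derivative}\label{sec:dbar}

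\begin{defn}
A bounded domain with $\mathcal C^1$ boundary is \emph{lineally convex} if the
complex tangent hyperplane at each boundary point does not meet the domain near
that point.
\end{defn}

From now on $\Omega$ is as in Theorem~\ref{thm:suff}, contains $0$, and has
diameter at most $1$. It has the following properties.
\begin{itemize}
\item[(G1)] Every boundary point lies on a complex hyperplane disjoint from $\Omega$.
\item[(G2)] The intersection of $\Omega$ with a complex line is empty, or connected and simply connected.
\item[(G3)] $\Omega$ is homeomorphic to a ball.
\end{itemize}
They are clear for convex domains. For the other case see
\cite[Section 4.6]{Hor94}, in particular Proposition 4.6.4, or
\cite[Chapter 2]{APS04}. By (G1), $\Omega$ is pseudoconvex.

We fix $s\ge0$ and a divisor $X$ satisfying \eqref{eq:B}. By (G3) the second
Cousin problem is solvable, so $X$ is the divisor of a holomorphic function
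$f_0$. Put $u=\log|f_0|^2$. We call \emph{potential} any function
\[
U=u-2\re F=\log|f_0e^{-F}|^2,\qquad F\in\mathcal O(\Omega),\quad F(0)=0 .
\]
Let $R=\sum z_j\,\partial/\partial z_j$. For every potential, $RU$ solves the
equation $\db v=\db(Ru)$.

The constants in $\lesssim$ and $\simeq$ may depend on $\Omega$, $X$, $s$,
$\alpha$, on objects chosen once and for all such as $f_0$, and on the constants
in the hypotheses of the statement being proved. They do not depend on anything
else. Integrals with no measure indicated are taken with respect to Lebesgue
measure.

In Section~\ref{sec:poly} we cover $\Omega$ by polydiscs $P_k$, with centers
$\zeta_k$ and volumes $V_k$, and we write $\delta_k=\delta(\zeta_k)$. The
normalized area $m_k$ of $X$ in $4P_k$ is defined at the end of
Section~\ref{sec:local}. For a potential $U$ we set
\[
a_k(U)=\frac1{V_k}\int_{P_k}|U|,\qquad r_k(U)=\frac1{V_k}\int_{2P_k}|RU| .
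\]
This section is devoted to the following result.

\begin{thm}\label{thm:dbar}
Let $H$ be a positive continuous function on $\Omega$, and put $H_k=H(\zeta_k)$.
Suppose that $H\simeq e^\varphi$ with $\varphi$ plurisubharmonic, and that
\[
H\simeq H_k\ \text{ on }5P_k,\qquad H\gtrsim1+H(0),\qquad m_k\lesssim H_k .
\]
Then there is a potential $U$ such that
\begin{equation}\label{eq:L2}
\sum_kV_k\,\delta_k^{1+s}\,\frac{r_k(U)^2}{H_k}\lesssim1 .
\end{equation}
\end{thm}

Since the work of Henkin and Skoda on strictly pseudoconvex domains
(\cite{Hen75,Sko76}), the usual way to the Nevanlinna class has been to solve the
$d$-equation for the current of integration on $X$, and then a $\db$-equation
with an estimate in $L^1(\partial\Omega)$. This was done for domains of finite
type in $\C^2$ by Chang, Nagel and Stein \cite{CNS92}. For convex domains of
finite type it is due to Bruna, Charpentier and Dupain \cite{BCD98} (strict
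type), Cumenge \cite{Cum01}, and Diederich and Mazzilli \cite{DM01}. The lineally
convex case is \cite{CDM14}. In infinite type, Ahn and Cho \cite{AC02} and Khanh
and Raich \cite{KR16} considered classes of convex domains in $\C^2$ whose
flatness is modelled on $\exp(-1/|z|^a)$ with $a<1$. For the polydisc, results of
this kind were obtained by Charpentier \cite{Cha84} and Andersson \cite{And85}.

In finite type the method rests on the Malliavin conditions, which improve the
Blaschke condition in the complex tangential directions. They fail when the
boundary contains a disc (see Section~\ref{sec:rem}). For this reason we estimate
only the derivative $RU$, and we do it in a quadratic norm. No integral kernel on
$\Omega$ is needed.

\subsection{Geometry and peak functions}

The norms introduced below and the estimates of the Bergman kernel and metric are
known (\cite{NPZ11}, see also \cite{Zim21}). We include the short proofs, because
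the functions which occur in them are used again in Section~\ref{sec:maj}.

\subsubsection{A family of polydiscs}\label{sec:poly}

Let $\mathcal A$ be the set of complex affine functions with no zero in $\Omega$.
We write $A'$ for the linear part of $A\in\mathcal A$. For $\zeta\in\Omega$ put
\[
|v|_\zeta=\sup_{A\in\mathcal A}\frac{|A'(v)|}{|A(\zeta)|},\qquad
q(z,\zeta)=1+|z-\zeta|_\zeta .
\]
By (G1), $|\xi-\zeta|_\zeta\ge1$ for all $\xi\in\partial\Omega$. Hence
$\{z:|z-\zeta|_\zeta<1\}\subset\Omega$, and $|\cdot|_\zeta$ is a norm. Also by
(G1),
\begin{equation}\label{eq:delta}
\frac1{\delta(\zeta)}=\sup_{A\in\mathcal A}\frac{\|A'\|}{|A(\zeta)|}.
\end{equation}
In particular $|v|_\zeta\le|v|/\delta(\zeta)$, and $-\log\delta$ is
plurisubharmonic. For $A\in\mathcal A$ and $z\in\Omega$ we have
\begin{equation}\label{eq:A}
(1-|z-\zeta|_\zeta)\,|A(\zeta)|\le|A(z)|\le q(z,\zeta)\,|A(\zeta)| .
\end{equation}
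It follows that $\delta(z)\le q(z,\zeta)\delta(\zeta)$, and that
\begin{equation}\label{eq:slow}
\tfrac23|\cdot|_\zeta\le|\cdot|_z\le2|\cdot|_\zeta
\quad\text{and}\quad\delta(z)\simeq\delta(\zeta)
\qquad\text{if }|z-\zeta|_\zeta\le\tfrac12 .
\end{equation}

The set of linear forms $A'/A(\zeta)$, $A\in\mathcal A$, is compact by Hurwitz's
theorem. Choose $\ell_1,\dots,\ell_n$ in this set with determinant of maximal
modulus. By Cramer's rule every form in the set is equal to $\sum c_j\ell_j$ with
$|c_j|\le1$. Therefore
\begin{equation}\label{eq:frame}
\max_j|\ell_j(v)|\le|v|_\zeta\le\sum_j|\ell_j(v)|,\qquad
\max_j\|\ell_j\|\simeq\frac1{\delta(\zeta)} ,
\end{equation}
and the dual basis $(e_j)$ satisfies $|e_j|_\zeta=1$. With $c_*=1/(10n)$ we define
\[
tP(\zeta)=\{z:\ |\ell_j(z-\zeta)|<tc_*,\ 1\le j\le n\}.
\]
Then \eqref{eq:slow} holds on $5P(\zeta)$. The volume $V(\zeta)$ of $P(\zeta)$ is
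comparable to that of the unit ball of $|\cdot|_\zeta$, so
\begin{equation}\label{eq:vol}
V(\zeta)\gtrsim\delta(\zeta)^{2n},\qquad
\int_{\C^n}q(\cdot,\zeta)^{-2n-1}\simeq V(\zeta).
\end{equation}

Take a maximal family of points $\zeta_k\in\Omega$, $k\ge1$, such that the balls
$\{|z-\zeta_k|_{\zeta_k}<c_*/5\}$ are disjoint, and put $P_k=P(\zeta_k)$. By
maximality and \eqref{eq:slow}, the $P_k$ cover $\Omega$. Write $j\sim k$ if
$5P_j$ meets $5P_k$. In that case the norms at $\zeta_j$ and $\zeta_k$ are
comparable, $\delta_j\simeq\delta_k$ and $V_j\simeq V_k$. A comparison of volumes
shows that the number of $j\sim k$ is bounded independently of $k$. Consequently
there is a smooth partition of unity $(\chi_k)$, with $\chi_k$ supported in
$2P_k$ and $|d\chi_k(z)v|\lesssim|v|_z$.

\subsubsection{Peak functions and the Bergman metric}

The next lemma uses Koebe's square root argument.

\begin{lem}\label{lem:peak}
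For each $\zeta\in\Omega$ there is $p_\zeta\in\mathcal O(\Omega)$ such that
\[
|p_\zeta(z)|\simeq\prod_{j=1}^n\bigl(1+|\ell_j(z-\zeta)|\bigr)^{-1}\le q(z,\zeta)^{-1},
\qquad z\in\Omega .
\]
\end{lem}

\begin{proof}
The function $A_j=1+\ell_j(\cdot-\zeta)$ belongs to $\mathcal A$. By (G3) it has a
holomorphic square root $g_j$ on $\Omega$ with $g_j(\zeta)=1$. We claim that
$|1+g_j|\ge1/3$.

Suppose that $|1+g_j(z)|<1/3$. Then $\re g_j(z)<0$, and $t=g_j(z)^2-1$ satisfies
$|t|<1$. The disc $\{\zeta+\lambda e_j:|\lambda|<1\}$ lies in $\Omega$, and
$\re g_j>0$ on it. At its point $z'=\zeta+te_j$ we have $A_j(z')=A_j(z)$. So $A_j$
is constant on the complex line through $z$ and $z'$. By (G2), $g_j$ is constant
on the intersection of this line with $\Omega$, which is a contradiction.

Thus $|1+g_j|^2\simeq1+|A_j|\simeq1+|\ell_j(\cdot-\zeta)|$, and we take
$p_\zeta=\prod_j(1+g_j)^{-2}$.
\end{proof}

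For a $(0,1)$-form $g$, let $\|g\|_z$ be the supremum of $|g(z)(\bar v)|$ over
$|v|_z\le1$.

\begin{lem}\label{lem:DF}
Let $\varphi$ be plurisubharmonic and let $g$ be a smooth $\db$-closed
$(0,1)$-form on $\Omega$. If the right-hand side below is finite, the equation
$\db v=g$ has a solution with
\[
\int_\Omega|v|^2e^{-\varphi}\lesssim\int_\Omega\|g\|_z^2\,e^{-\varphi}.
\]
\end{lem}

\begin{proof}
We use the theorem of Donnelly and Fefferman (\cite{DF83}, see also \cite{BC00}).
It says that if $\Phi$ is smooth and strictly plurisubharmonic on a pseudoconvex
domain, and $i\partial\Phi\wedge\db\Phi\le i\partial\db\Phi$, then there is a
solution with
$\int|v|^2e^{-\varphi}\le C\int|g|^2_{i\partial\db\Phi}e^{-\varphi}$, where $C$ is
an absolute constant.

Let $\mathcal K(z,\zeta)$ be the Bergman kernel of $\Omega$ and
$\mathcal K(\zeta)=\mathcal K(\zeta,\zeta)$. The mean value inequality gives
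$\mathcal K(\zeta)\le1/V(\zeta)$. By \eqref{eq:vol}, the functions
$p_\zeta^{n+2}$ and $\ell_j(\cdot-\zeta)p_\zeta^{n+2}$ have squared $L^2$ norm
$\lesssim V(\zeta)$. Inserting them in the extremal problems which define the
kernel and the metric, we get
\[
\mathcal K(\zeta)\simeq\frac1{V(\zeta)},\qquad
\sum(\log\mathcal K)_{j\bar l}(\zeta)\,v_j\bar v_l\gtrsim|v|_\zeta^2 .
\]
For $z\in P(\zeta)$ we have
$|\mathcal K(z,\zeta)|\le(\mathcal K(z)\mathcal K(\zeta))^{1/2}\lesssim\mathcal K(\zeta)$.
Cauchy's inequality then gives $|\partial\log\mathcal K(\zeta)v|\lesssim|v|_\zeta$.
So we may take $\Phi=c\log\mathcal K$ with $c>0$ small.
\end{proof}

\subsubsection{The radial field and an adapted distance}

\begin{lem}\label{lem:prim}
If $\Gamma\in\mathcal O(\Omega)$ and $\Gamma(0)=0$, there is a unique
$F\in\mathcal O(\Omega)$ with $F(0)=0$ and $RF=\Gamma$. For every compact
$K\subset\Omega$ there are a compact $K'\subset\Omega$ and a constant $C_K$,
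independent of $\Gamma$, such that $\sup_K|F|\le C_K\int_{K'}|\Gamma|$.
\end{lem}

\begin{proof}
Put $F(z)=\int_0^1\Gamma(\lambda z)\,d\lambda/\lambda$, the integral being taken
along a path in $\{\lambda:\lambda z\in\Omega\}$. By (G2) it does not depend on
the path. One path serves for all points near a given $z$, so $F$ is holomorphic.
The estimate follows by compactness, with Schwarz's lemma near $\lambda=0$. A
change of variable gives $RF=\Gamma$. Uniqueness is seen on the Taylor series at
$0$.
\end{proof}

\begin{lem}\label{lem:rho}
There are $\rho\in\mathcal C^\infty(\Omega)$ with $0<\rho\le1$, a number
$\rho_0>0$, and a real vector field $Y_0=\re(\beta_0R)$ with
$\beta_0\in\mathcal C^\infty(\C^n)$, such that
\[
\rho\simeq\delta,\qquad|\nabla\rho|\lesssim1,\qquad
Y_0\rho\ge1\ \text{ on }\{\rho\le3\rho_0\},
\]
and, for every continuous $\varphi\ge0$,
\begin{equation}\label{eq:carleson}
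\int_\Omega\varphi\,\rho\,|\nabla^2\rho|^2\lesssim\int_{\partial\Omega}\varphi^*\,d\sigma .
\end{equation}
\end{lem}

\begin{proof}
If $\Omega$ is convex, take $\beta_0=-1$. Otherwise let $r$ be a $\mathcal C^1$
defining function. No complex tangent hyperplane contains $0$, so $Rr\ne0$ on
$\partial\Omega$. We take $\beta_0$ uniformly close to $-\overline{Rr}$ there. In
both cases each boundary point has a neighborhood with smooth coordinates $(y,t)$
in which $Y_0=\partial/\partial t$ and $\Omega=\{t>h(y)\}$, with $h$ Lipschitz. In
the convex case these are logarithmic polar coordinates.

Above a Lipschitz graph we have Dahlberg's adapted distance (see \cite{DKPV97}).
This is a smooth function $\tilde\rho\simeq\delta$ such that
$|\nabla\tilde\rho|\lesssim1$, $\partial\tilde\rho/\partial t\gtrsim1$, and
$\delta|\nabla^2\tilde\rho|^2$ is the density of a Carleson measure for Euclidean
balls. We glue finitely many of these functions, and the constant $1$ in the
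interior, by a smooth partition of unity. The extra terms are $O(\delta)$ in the
first derivatives and $O(1)$ in the second, so the same properties hold for the
sum near $\partial\Omega$. It remains to multiply this sum and $\beta_0$ by
positive constants. Inequality \eqref{eq:carleson} is Carleson's lemma.
\end{proof}

When $\partial\Omega$ is smooth, $-\rho$ can simply be a smooth defining function.

Put $\Omega_0=\{\rho\ge\rho_0\}$. For $\xi\in\partial\Omega$ and $0<t\le2\rho_0$,
let $\xi_t$ be the first point with $\rho=t$ on the integral curve of $Y_0$
starting from $\xi$. We take $\rho_0$ so small that $(\xi,t)\mapsto\xi_t$ is a
bi-Lipschitz parametrization of $\{\rho\le2\rho_0\}$. If
$\varphi\in W^{1,1}_{\mathrm{loc}}(\Omega)$ is \emph{real}, then
$|Y_0\varphi|\lesssim|R\varphi|$. Hence, on almost every curve,
\begin{equation}\label{eq:line}
|\varphi(\xi_t)|\lesssim\int_t^{2\rho_0}|R\varphi(\xi_\tau)|\,d\tau
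+\int_{\rho_0}^{2\rho_0}|\varphi(\xi_\tau)|\,d\tau .
\end{equation}
Let $\vartheta:[0,1]\to[0,1]$ be Lipschitz and nondecreasing, with
$\vartheta(0)=0$. Multiplying \eqref{eq:line} by $\vartheta'(t)$ and integrating,
we obtain, with a constant independent of $\vartheta$,
\begin{equation}\label{eq:hardy}
\int_{\Omega\setminus\Omega_0}\vartheta'(\rho)|\varphi|
\lesssim\int_\Omega\vartheta(\rho)|R\varphi|+\int_{\Omega_0}|\varphi| .
\end{equation}
This applies to potentials. For them the last term is controlled by
Lemma~\ref{lem:prim}: since $RF=Ru-RU$,
\begin{equation}\label{eq:interior}
\int_{\Omega_0}|U|\lesssim1+\int_\Omega\delta^{s+n+2}|RU| .
\end{equation}

\subsection{Local estimates}\label{sec:local}

Let $D$ be the unit polydisc of $\C^n$. In the next lemma the constants depend
only on $n$.

\begin{lem}\label{lem:local}
Let $U$ be an integrable plurisubharmonic function on $5D$, and let
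$Z=\sum Z_j\,\partial/\partial z_j$ be a holomorphic vector field on $5D$. Let $m$
and $b$ be the masses on $4D$ of the positive measures $\Delta U$ and
$\sum Z_j\bar Z_lU_{j\bar l}$.
\begin{enumerate}
\item There is $G\in\mathcal O(3D)$ with $\int_{3D}|ZU-G|\lesssim(mb)^{1/2}$.
\item If $\int_{5D}|U|\le M$, then $m\lesssim M$, $\sup_{4D}U\lesssim M$,
$\int_{4D}U^4\lesssim M^4$, and
\begin{equation}\label{eq:energy}
\int_{D\cap\{U\ge-M\}}|ZU|^2\lesssim Mb+\Bigl(\int_{2D}|ZU|\Bigr)^2 .
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
(1) Put $h=ZU$. By the Cauchy--Schwarz inequality for positive currents, the
measures $h_{\bar l}=\sum_jZ_jU_{j\bar l}$ have total variation
$\lesssim(mb)^{1/2}$ on $4D$. Let $\chi$ be a cutoff function of one variable,
supported in $\{|\lambda|<4\}$ and equal to $1$ near $\{|\lambda|\le3\}$. Denote by
$T_l$ and $\Pi_l$ the operators which multiply by $\chi(z_l)$ and by
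$(\partial\chi/\partial\bar\lambda)(z_l)$ respectively, and then take the Cauchy
transform in $z_l$. For $|z_l|<3$ we have $h=\Pi_lh+T_lh_{\bar l}$. The function
$G=\Pi_1\cdots\Pi_nh$ is holomorphic in $3D$, and there
\[
h-G=\sum_l\Pi_1\cdots\Pi_{l-1}T_lh_{\bar l}.
\]
All these operators are bounded on $L^1$. This gives the estimate for smooth $h$,
and the general case follows by regularization.

(2) By homogeneity we may assume $M=1$. The bounds on $m$ and on $\sup U$ hold for
all subharmonic functions. The bound in $L^4$ holds because a family of
plurisubharmonic functions which is bounded in $L^1_{\mathrm{loc}}$ is bounded in
$L^p_{\mathrm{loc}}$ for every finite $p$ (\cite[Section 4.1]{Hor94}).

For \eqref{eq:energy} we use the twisted $L^2$ estimate of Ohsawa and Takegoshi
\cite{OT87}, in the form given in \cite{Dem00}. Let $\eta,\eta_1$ be bounded smooth
positive functions on a pseudoconvex domain such that
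$\omega=-i\partial\db\eta-\eta_1^{-1}i\partial\eta\wedge\db\eta$ is positive
definite. Then for $\db$-closed $g$ the equation $\db v=g$ has a solution with
$\int|v|^2/(\eta+\eta_1)\le C\int|g|_\omega^2$, where $C$ is absolute.

Choose a constant $C_1$ such that $\varphi=U-C_1\le-2$ on $4D$. Let $\varphi_\nu$
be the standard regularization of $\varphi$ at scale $1/\nu$, plus $|z|^2/\nu$. For
large $\nu$ we have $\varphi\le\varphi_\nu\le-1$ near $3\overline D$. Take
$\eta=-\varphi_\nu+\log(-\varphi_\nu)$ and $\eta_1=4\varphi_\nu^2$. Then
$\partial\eta=-(1+1/|\varphi_\nu|)\partial\varphi_\nu$ and
\[
-i\partial\db\eta=\Bigl(1+\frac1{|\varphi_\nu|}\Bigr)i\partial\db\varphi_\nu
+\frac{i\partial\varphi_\nu\wedge\db\varphi_\nu}{\varphi_\nu^2}.
\]
So $\omega\ge i\partial\db\varphi_\nu$, and $\eta+\eta_1\le6\varphi^2$. For
$g=\db(Z\varphi_\nu)$ we have
$|g|^2_{i\partial\db\varphi_\nu}=\sum Z_j\bar Z_l(\varphi_\nu)_{j\bar l}$. We thus
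find $G_\nu\in\mathcal O(3D)$ with
\[
\limsup_\nu\int_{3D}\frac{|Z\varphi_\nu-G_\nu|^2}{\varphi^2}\lesssim b .
\]
Now $\int_{3D}\varphi^2\lesssim1$, and $Z\varphi_\nu\to ZU$ in $L^1(3D)$. Hence
$(G_\nu)$ is bounded in $L^1(3D)$. By Fatou's lemma, the limit $G$ of a subsequence
satisfies
\[
\int_{3D}\frac{|ZU-G|^2}{\varphi^2}\lesssim b,
\qquad\text{and therefore}\qquad\int_{3D}|ZU-G|\lesssim b^{1/2}.
\]
The second inequality gives $\sup_D|G|\lesssim b^{1/2}+\int_{2D}|ZU|$. Since
$|\varphi|\lesssim1$ on $\{U\ge-1\}$, the first one gives \eqref{eq:energy}.
\end{proof}

We apply the lemma to potentials, with $Z=R$, in the affine coordinates which carry
$P_k$ onto $D$. The corresponding numbers $m$ and $b$ are denoted by $m_k$ and
$b_k$. They are the same for all potentials. The measure
$\mu=\sum z_j\bar z_lu_{j\bar l}$ satisfies $\mu\lesssim\Delta u\simeq\sigma_X$, by
the Poincar\'e--Lelong formula. We have $b_k\simeq\mu(4P_k)/V_k$. As the vectors
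$e_j$ have Euclidean length at most $1$, we also have
$m_k\lesssim\sigma_X(4P_k)/V_k$. By \eqref{eq:B} and \eqref{eq:vol},
\begin{equation}\label{eq:mb}
\sum_kV_k\,\delta_k^{1+s}\,b_k\lesssim1,\qquad m_k\lesssim\delta_k^{-2n-1-s}.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:dbar}}

Lemma~\ref{lem:local}\,(1) gives $G_k\in\mathcal O(3P_k)$ with
\[
\frac1{V_k}\int_{3P_k}|Ru-G_k|\lesssim(H_kb_k)^{1/2}.
\]
If $z\in2P_j\cap2P_k$, the ball $\{y:|y-z|_z<c_*/2\}$ lies in $3P_j\cap3P_k$. By the
mean value inequality, $|G_j-G_k|(z)\lesssim(H_jb_j)^{1/2}+(H_kb_k)^{1/2}$.

Put $G=\sum\chi_jG_j$. On $P_k$ we have $\db G=\sum_j(G_j-G_k)\db\chi_j$. Since
$H_j\simeq H_k$ for $j\sim k$, it follows that
\[
\sup_{z\in P_k}\|\db G\|_z^2+\Bigl(\frac1{V_k}\int_{2P_k}|Ru-G|\Bigr)^2
\lesssim H_k\sum_{j\sim k}b_j .
\]
We apply Lemma~\ref{lem:DF} with the plurisubharmonic weight
$\varphi-(1+s)\log\delta$. By \eqref{eq:mb} we get a solution of $\db v=\db G$ with
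$\int_\Omega|v|^2\delta^{1+s}/H\lesssim1$. The function $\Gamma=G-v$ is
holomorphic, and
\begin{equation}\label{eq:Gamma}
\sum_k\frac{V_k\,\delta_k^{1+s}}{H_k}\Bigl(\frac1{V_k}\int_{2P_k}|Ru-\Gamma|\Bigr)^2\lesssim1 .
\end{equation}
Fix an index $k$ with $0\in P_k$. The corresponding term and the mean value
inequality give $|\Gamma(0)|^2\lesssim1+H(0)\lesssim\inf H$. Hence
\eqref{eq:Gamma} remains true with $\Gamma-\Gamma(0)$ in place of $\Gamma$. By
Lemma~\ref{lem:prim} we can write $\Gamma-\Gamma(0)=RF$ with $F(0)=0$. The
potential $U=u-2\re F$ has $RU=Ru-RF$, so it satisfies \eqref{eq:L2}. \qed

\section{Nonisotropic majorants of the potentials}\label{sec:maj}

In order to work with finite quantities, we damp the weight $t^s$ near $0$. For
$0<\varepsilon\le1$ put
\[
\theta(t)=\theta_\varepsilon(t)=t^s\min(1,t/\varepsilon)^{n+1},\qquad
\theta_k=\theta(\delta_k).
\]
The function $\theta$ is nondecreasing. It satisfies
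$t^{s+n+1}\le\theta(t)\le t^s$ on $[0,1]$, and
$\theta(\lambda t)\le\lambda^{s+n+1}\theta(t)$ for $\lambda\ge1$. In integrals over
$\Omega$ we write $\theta$ for $\theta(\rho)$. \emph{All implicit constants are
independent of $\varepsilon$.}

Let $\ell_{k1},\dots,\ell_{kn}$ be the forms chosen at $\zeta_k$. Let $N=s+3n+2$
and $\Lambda=1+\sup_\Omega|Y_0|$, and define
\[
t_{kj}(z)=1+|\ell_{kj}(z-\zeta_k)|+\Lambda\|\ell_{kj}\|\,\rho(z),\qquad
\psi_k=\prod_{j=1}^nt_{kj}^{-N}.
\]
The term containing $\rho$ does not change the order of magnitude of $\psi_k$. Its
role is to make $\psi_k$ monotone along $Y_0$.

\begin{defn}
A \emph{majorant} is a series $H=\sum c_k\psi_k$, given with its coefficients
$c_k\ge0$, such that
\[
\|H\|=\sum_kc_k\,\frac{\theta_kV_k}{\delta_k}<\infty .
\]
We put $H_k=H(\zeta_k)$. We say that $H$ \emph{dominates} the potential $U$ if
$a_k(U)\le H_k$ for all $k$.
\end{defn}

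\begin{thm}\label{thm:maj}
For each $\varepsilon\in(0,1]$ there is a potential dominated by a majorant $H$
with $\|H\|\lesssim1$.
\end{thm}

We begin with the properties of the functions $\psi_k$ and of majorants.

\begin{lem}\label{lem:psi}
The functions $\psi_k$ are Lipschitz and satisfy:
\begin{enumerate}
\item $\psi_k\simeq|p_{\zeta_k}|^N$ on $\Omega$, and $\psi_k\simeq1$ on $P_k$;
\item $\psi_k(z)\lesssim q(y,z)^{nN}\psi_k(y)$ for $y,z\in\Omega$;
\item $|\nabla\psi_k|\lesssim\psi_k/\max(\delta,\delta_k)$;
\item $-Y_0\psi_k\ge0$ on $\{\rho<3\rho_0\}$, and $-Y_0\psi_k\gtrsim1/\delta_k$ on
$P_k\cap\{\rho<3\rho_0\}$;
\item $\int_\Omega\theta\psi_k\lesssim\theta_kV_k$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $A=1+\ell_{kj}(\cdot-\zeta_k)\in\mathcal A$. By \eqref{eq:delta} we have
$\|\ell_{kj}\|\delta\le|A|$. So
$t_{kj}\simeq1+|A|\simeq1+|\ell_{kj}(\cdot-\zeta_k)|$. This gives (1), and (2)
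follows from \eqref{eq:A}.

Next,
$|\nabla t_{kj}|\lesssim\|\ell_{kj}\|\lesssim t_{kj}/\max(\delta,\delta_k)$, which is
(3). On $\{\rho<3\rho_0\}$ the choice of $\Lambda$ gives
$Y_0t_{kj}\ge\|\ell_{kj}\|$ almost everywhere. Hence
$-Y_0\psi_k\ge\psi_k\sum_j\|\ell_{kj}\|/t_{kj}$, and (4) follows from
\eqref{eq:frame}.

Finally $\delta\le q(\cdot,\zeta_k)\delta_k$, so
$\theta\psi_k\lesssim\theta_k\,q(\cdot,\zeta_k)^{s+n+1-N}$. Now (5) follows from
\eqref{eq:vol}.
\end{proof}

\begin{lem}\label{lem:H}
A nonzero majorant $H$ is locally Lipschitz and comparable to $e^\varphi$ for some
plurisubharmonic $\varphi$. It satisfies $H\simeq H_k$ on $5P_k$, $H\gtrsim H(0)$,
$|\nabla H|\lesssim H/\delta$, and
\begin{equation}\label{eq:Hnorm}
\int_\Omega\theta\,(H+|\nabla H|)+\int_{\partial\Omega}(\theta H)^*\,d\sigma\lesssim\|H\| .
\end{equation}
If $H$ dominates $U$, then
\begin{equation}\label{eq:dom}
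\int_{5P_k}|U|\lesssim V_kH_k,\qquad m_k\lesssim H_k,\qquad U^+\lesssim H,\qquad
\int_{P_k}(U/H)^4\lesssim V_k .
\end{equation}
\end{lem}

\begin{proof}
We refer to the items of Lemma~\ref{lem:psi}. By (5) the series converges at some
point, so by (2) it converges locally uniformly. By (1) we can take
$\varphi=\log\sum c_k|p_{\zeta_k}|^N$. The pointwise estimates follow from (2),
\eqref{eq:slow} and (3). The bound for the first integral in \eqref{eq:Hnorm}
follows from (3) and (5).

Let $|z-\xi|<\alpha\delta(z)$ and $t=\min(\rho(z),\rho_0)$. Then $t\simeq\delta(z)$
and $|\xi_t-z|\lesssim\delta(z)$, so $q(\xi_t,z)\lesssim1$. By (2) and
\eqref{eq:line}, for almost every $\xi$,
\[
\theta(\rho(z))H(z)\lesssim\theta(t)H(\xi_t)\lesssim
\int_0^{2\rho_0}\theta(\tau)\,(H+|\nabla H|)(\xi_\tau)\,d\tau .
\]
Integrating in $\xi$ completes the proof of \eqref{eq:Hnorm}.

The first inequality in \eqref{eq:dom} holds because $5P_k$ is covered by the $P_j$
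with $j\sim k$. The others then follow from Lemma~\ref{lem:local}\,(2).
\end{proof}

\begin{lem}\label{lem:finite}
Let $H$ and $U$ be as in Theorem~\ref{thm:dbar}, and suppose that
$\int_\Omega\delta^{s+2n+1}H<\infty$. Then
$\sum_k\frac{a_k(U)}{\psi_k(\zeta_k)}\,\psi_k$ is a majorant, and it dominates $U$.
\end{lem}

\begin{proof}
By \eqref{eq:L2} and the Cauchy--Schwarz inequality,
\[
\int_\Omega\delta^{s+n+1}|RU|\lesssim\sum_kV_k\delta_k^{s+n+1}r_k(U)
\lesssim\Bigl(\int_\Omega\delta^{s+2n+1}H\Bigr)^{1/2}<\infty .
\]
By \eqref{eq:hardy} with $\vartheta(t)=t^{s+n+1}$, the integral
$\int_\Omega\delta^{s+n}|U|$ is finite. Since
$\theta_k\le\varepsilon^{-n-1}\delta_k^{s+n+1}$, the series has finite norm. It
clearly dominates $U$.
\end{proof}

The main point is the following improvement.

\begin{lem}\label{lem:improve}
If a majorant $H$ dominates some potential, then there are a potential $U$ and a
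majorant $H'$ dominating $U$ such that $\|H'\|\lesssim(1+\|H\|)^{1/2}$.
\end{lem}

\begin{proof}
We have $\psi_1\simeq1$ on $\Omega$ and $\|\psi_1\|\lesssim1$. Replacing $H$ by
$H+\psi_1$, we may therefore assume that $H\gtrsim1$. Put $L=(1+\|H\|)^{1/2}$. By
Lemma~\ref{lem:H}, Theorem~\ref{thm:dbar} applies to $H$. Let $U$ be the potential
it provides, and write $a_k=a_k(U)$, $r_k=r_k(U)$.

Since $\theta_k\le\delta_k^s$, \eqref{eq:L2} and the Cauchy--Schwarz inequality give
$\int_\Omega\rho\theta|RU|\lesssim(\int_\Omega\theta H)^{1/2}\lesssim L$. We use
\eqref{eq:hardy} with $\vartheta(t)=\int_0^t\theta\le t\theta(t)$, and then
\eqref{eq:interior}. This yields
\begin{equation}\label{eq:low}
\sum_ka_k\theta_kV_k\lesssim\int_\Omega\theta|U|\lesssim L .
\end{equation}

\emph{First step: choice of $H'$.} We want a majorant which contains $\psi_k$ only
where it is needed. Let $Q=\prod_k[0,a_k/\psi_k(\zeta_k)]$, with the product
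topology. Consider the map of $Q$ into itself whose $k$-th component is
\[
(c_j)_j\longmapsto\frac1{\psi_k(\zeta_k)}
\Bigl(a_k-\frac{H_k}L-\sum_{j\ne k}c_j\psi_j(\zeta_k)\Bigr)^+ .
\]
Lemma~\ref{lem:finite} applies, by \eqref{eq:Hnorm}. So each of these series
converges uniformly on $Q$, and the map is continuous. By the Schauder--Tychonoff
theorem it has a fixed point $(c_k)$. Put
\[
H'=\frac HL+\sum_kc_k\psi_k .
\]
By Lemma~\ref{lem:finite} again, $\|H'\|<\infty$. The fixed point equation gives
\begin{equation}\label{eq:contact}
H'_k\ge a_k\ \text{ for all }k,\qquad H'_k=a_k\ \text{ if }c_k>0 .
\end{equation}
In particular $H'$ dominates $U$. As $c_k\lesssim a_k$, we get from \eqref{eq:low}
\begin{equation}\label{eq:lowH}
\sum_kc_k\theta_kV_k\lesssim L,\qquad\int_\Omega\theta H'\lesssim L .
\end{equation}

\emph{Second step: an integral which controls $\|H'\|$.} Let $\chi$ be a smooth
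function on $\mathbb R$ with $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported
in $[-2,2]$. Put $\beta=\chi(\rho/\rho_0)\beta_0$ and $Y=\re(\beta R)$. Then
$Y\rho\ge0$, and $-Y\psi_k\ge0$ for all $k$, on the whole of $\Omega$.

Let $T\ge1$ be a parameter. We write $C_T$ for constants which may depend on it.
Define
\[
\phi(t)=t^2\chi(t/T),\qquad\Psi(t)=t\phi'(t)-\phi(t),\qquad x=\frac U{H'},
\]
and
\[
J=\int_\Omega\theta\,\Psi(x)\,(-YH') .
\]
The integral converges absolutely, because $\Psi$ is bounded. We have $\Psi(t)=t^2$
for $|t|\le T$, and $|\Psi(t)|\le Ct^2$ for all $t$. Hence
$\Psi(t)\ge t^2-Ct^4/T^2$, with $C$ independent of $T$.

By \eqref{eq:dom} for $H'$ and by Lemma~\ref{lem:psi}, for every $k$,
\[
\int_\Omega\theta x^4|\nabla\psi_k|
\lesssim\frac1{\delta_k}\sum_j\theta_j\psi_k(\zeta_j)V_j
\lesssim\frac1{\delta_k}\int_\Omega\theta\psi_k\lesssim\frac{\theta_kV_k}{\delta_k}.
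\]
Therefore $\int_\Omega\theta x^4|YH'|\lesssim\|H'\|$.

If $c_k>0$, then \eqref{eq:contact} gives $\int_{P_k}|x|\simeq V_k$, and so
$\int_{P_k}x^2\gtrsim V_k$. By Lemma~\ref{lem:psi}\,(4),
\[
\int_\Omega\theta x^2(-YH')\ge\sum_kc_k\int_{P_k}\theta x^2(-Y\psi_k)
\gtrsim\sum_{P_k\cap\Omega_0=\emptyset}c_k\frac{\theta_kV_k}{\delta_k}.
\]
The omitted indices have $\delta_k\gtrsim1$. By \eqref{eq:lowH} they contribute
$O(L)$ to $\|H'\|$, and so does $H/L$. Altogether
\begin{equation}\label{eq:Jlow}
J\ge(c-CT^{-2})\|H'\|-CL,
\end{equation}
with $c>0$ and $C$ independent of $T$.

\emph{Third step: upper bound for $J$.} We apply \eqref{eq:energy} in $P_k$ with
$M=CTH'_k$ and $C$ large, as \eqref{eq:dom} allows. Using $H'\ge H/L$,
\eqref{eq:mb} and \eqref{eq:L2}, we find
\begin{equation}\label{eq:E}
E:=\int_{\{|x|\le2T\}}\rho\theta\,\frac{|RU|^2}{H'}
\le C_T\sum_kV_k\delta_k^{1+s}\Bigl(b_k+\frac{r_k^2}{H'_k}\Bigr)\le C_TL .
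\end{equation}
We now compare $J$ with $E$. The argument is modelled on the estimate of the maximal
function by the area integral (\cite{FS72}), and on the integration by parts against
the adapted distance used in Lipschitz domains (\cite{DKPV97}).

The functions $B=H'\phi(x)$ and $g=\phi'(x)$ vanish near $X$, and they are locally
Lipschitz in $\Omega$. They satisfy $0\le B\le4T^2H'$ and
\[
\Psi(x)(-YH')=YB-g\,YU .
\]
For $\tau>0$ put $\theta^\tau(t)=\theta((t-\tau)^+)$ and
$W(t)=\int_0^t\theta^\tau\le t\theta(t)$. The functions $\theta^\tau(\rho)$ and
$W(\rho)$ have compact support in $\Omega$. Since $B\ge0$ and $Y\rho\ge0$,
\begin{equation}\label{eq:first}
\int_\Omega\theta^\tau(\rho)\,YB
=-\int_\Omega\bigl((\theta^\tau)'(\rho)\,Y\rho+\theta^\tau(\rho)\dv Y\bigr)B
\le C_T\int_\Omega\theta H'\le C_TL .
\end{equation}

On $\{\rho\le3\rho_0\}$ we have $|R\rho|\gtrsim1$. So $\kappa=\beta/\bar R\rho$,
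extended by $0$, is smooth and bounded in $\Omega$, with
$|\nabla\kappa|\lesssim1+|\nabla^2\rho|$. Moreover
$\theta^\tau(\rho)\beta=\kappa\,\bar R(W(\rho))$. The function $RU$ is holomorphic
off $X$, hence near the support of $g$. An integration by parts gives
\[
\int_\Omega\theta^\tau(\rho)\,g\,YU
=\re\int_\Omega\bar R(W(\rho))\,\kappa g\,RU
=-\re\int_\Omega W(\rho)\,RU\,(\bar R+n)(\kappa g).
\]
The last integrand vanishes outside $\{|x|\le2T\}$, and
$|\bar Rg|\le C_T(|RU|+|\nabla H'|)/H'$ because $U$ is real. By the Cauchy--Schwarz
inequality, the modulus of the last integral is at most
\[
C_TE+C_TE^{1/2}\Bigl(\int_\Omega\rho\theta\Bigl[H'+H'|\nabla^2\rho|^2
+\frac{|\nabla H'|^2}{H'}\Bigr]\Bigr)^{1/2}.
\]
The integral in parentheses is $\lesssim\|H'\|$, by \eqref{eq:Hnorm}. Here we use
\eqref{eq:carleson} for the second term and $\rho|\nabla H'|\lesssim H'$ for the
third. We combine this with \eqref{eq:E} and \eqref{eq:first}, and let $\tau\to0$. By
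dominated convergence,
\begin{equation}\label{eq:Jup}
J\le C_T\bigl(L+(L\|H'\|)^{1/2}\bigr).
\end{equation}

Finally we fix $T$ so that $CT^{-2}\le c/2$ in \eqref{eq:Jlow}. Then \eqref{eq:Jup}
gives $\|H'\|\lesssim L+(L\|H'\|)^{1/2}$. As $\|H'\|$ is finite, we conclude that
$\|H'\|\lesssim L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:maj}]
Let $I$ be the infimum of $\|H\|$ over all majorants which dominate some potential.
By \eqref{eq:mb}, the function $\delta^{-2n-1-s}$ satisfies the hypotheses of
Theorem~\ref{thm:dbar} and of Lemma~\ref{lem:finite}. Hence $I<\infty$.
Lemma~\ref{lem:improve} gives $I\lesssim(1+I)^{1/2}$, and so $I\lesssim1$.
\end{proof}

\section{Characterization of the zero sets}\label{sec:zeros}

\subsection{Sufficiency: proof of Theorem~\ref{thm:suff}}

For each $\varepsilon$, let $U_\varepsilon=u-2\re F_\varepsilon$ and $H_\varepsilon$ be
given by Theorem~\ref{thm:maj}. By \eqref{eq:dom} and \eqref{eq:Hnorm},
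\[
\int_\Omega\delta^{s+n+1}|U_\varepsilon|\lesssim\int_\Omega\theta_\varepsilon H_\varepsilon\lesssim1 .
\]
So the harmonic functions $\re F_\varepsilon$ are bounded in
$L^1_{\mathrm{loc}}(\Omega)$. Since $F_\varepsilon(0)=0$, there is a sequence
$\varepsilon\to0$ along which $F_\varepsilon$ converges locally uniformly to some
$F\in\mathcal O(\Omega)$. The function $f=f_0e^{-F}$ has divisor $X$. By
\eqref{eq:dom}, along this sequence,
\[
\log^+|f|\lesssim\liminf H_\varepsilon\qquad\text{at every point of }\Omega .
\]

Suppose $s=0$. At each point of $\Omega$ we have $\theta_\varepsilon(\rho)=1$ for small
$\varepsilon$. Hence $(\log^+|f|)^*\lesssim\liminf(\theta_\varepsilon H_\varepsilon)^*$.
By \eqref{eq:Hnorm} and Fatou's lemma, $(\log^+|f|)^*$ is integrable on
$\partial\Omega$.

Suppose $s>0$. Then $\theta_\varepsilon'(t)=st^{s-1}$ for $t>\varepsilon$. By
\eqref{eq:hardy} with $\vartheta=\theta_\varepsilon$, and by \eqref{eq:Hnorm},
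\[
\int_{\{\varepsilon<\rho<\rho_0\}}\rho^{s-1}H_\varepsilon\lesssim1 .
\]
Fatou's lemma gives $\int_\Omega\delta^{s-1}\log^+|f|<\infty$. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

For $s>0$ the sufficiency of \eqref{eq:B} is contained in Theorem~\ref{thm:suff}. For
$s=0$ and small $t$, the integral curves of $Y_0$ carry $\partial\Omega$ onto
$\{r=-t\}$ with bounded Jacobian. If $\alpha$ is large, the image $z$ of $\xi$ satisfies
$|z-\xi|<\alpha\delta(z)$. So the function given by Theorem~\ref{thm:suff} belongs to
$\mathcal N_0(\Omega)$.

The necessity is classical for smooth boundaries. We check it for
$\mathcal C^{1,\gamma}$ boundaries. Let $f\in\mathcal N_s(\Omega)$ have divisor $X$,
put $U=\log|f|^2$, and choose $z_0$ with $f(z_0)\ne0$. Let $\mathcal G>0$ be the Green
function of $\Omega$ for the Laplacian, with pole $z_0$. Near $\partial\Omega$ we have
$\mathcal G\simeq\delta$ (\cite{Wid67}), and hence
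$|\nabla\mathcal G|\lesssim\mathcal G/\delta\lesssim1$.

Let $t_0$ be small and $0<t<t_0$. Take a smooth convex function $W_t$ which vanishes
on $[0,t]$, has derivative $1$ on $[2t,\infty)$, and satisfies $W_t''\le2/t$. The
function $W_t(\mathcal G)$ has compact support in $\Omega$. Its Laplacian is
$W_t''(\mathcal G)|\nabla\mathcal G|^2$ minus the Dirac mass at $z_0$. Therefore
\[
\int_\Omega(\mathcal G-2t)^+\Delta U\le\int_\Omega W_t(\mathcal G)\,\Delta U
\le\frac Ct\int_{\{t<\mathcal G<2t\}}U^++|U(z_0)| .
\]
If $s=0$, the right-hand side is bounded by the coarea formula, and we let $t\to0$. If
$s>0$, we multiply by $t^{s-1}$ and integrate over $(0,t_0)$. In both cases
$\int_{\{\mathcal G<t_0\}}\mathcal G^{1+s}\Delta U<\infty$, which is \eqref{eq:B}. \qed

\section{Remarks}\label{sec:rem}

The Malliavin conditions of \cite{BCD98,CDM14} do not extend to our domains. Let
$\Omega$ be a smooth convex domain in $\C^2$ which coincides with the bidisc in
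$\{|z_2|<1/2\}$, and let $X=\{z_2=0\}$. This divisor has finite area. Along $X$ the
tangential radius $\tau$ of the extremal polydiscs is comparable to $1$. The
nonisotropic mass estimated in those papers is then comparable to
$\int\tau^2\delta^{-1}d\sigma_X$, which is infinite. Theorem~\ref{thm:maj} retains only
the bound $m_k\lesssim H_k$. It controls the supremum of the normalized areas along a
transversal curve, instead of their sum over all scales.

Some smoothness is needed for the converse of Theorem~\ref{thm:suff}. Let $\Omega$ be
the product of a square and a disc. Let $w_j$ be points on a diagonal of the square, at
distance $1/j$ from a corner. The Green function of the square is $O(j^{-2})$ at $w_j$,
so these points are the zeros of a bounded holomorphic function of $z_1$. Its divisor in
$\Omega$ satisfies $\int\delta\,d\sigma_X\simeq\sum1/j=\infty$.

The construction is nonlinear, since the weight in the $\db$-equation depends on the
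divisor. It uses lineal convexity through the polydiscs, the functions $p_\zeta$ and the
transversality of $R$. We do not know whether Theorem~\ref{thm:main} holds for principal
divisors in every smooth bounded pseudoconvex domain.

\end{document}
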